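\documentclass[12pt]{amsart}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm,amsfonts}

\newtheorem{lemma}{Lemma}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{theor}{Theorem}
\theoremstyle{definition}
\newtheorem{defin}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\e}{\varepsilon}
\newcommand{\tw}{\operatorname{tw}}
\newcommand{\mes}{\operatorname{mes}}

\begin{document}
\title[Quantitative forms of Krivine's theorem]{The sharp form of Krivine's theorem for disjoint blocks, and a tower lower bound for successive blocks.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how many linearly independent vectors of an arbitrary normed space are needed to produce $k$ disjoint blocks that are almost isometrically equivalent to the unit vector basis of $\ell^p_k$ for some $p$. For accuracy $\e\le 1/2$ and large $k$, the logarithm of this number equals $\e^{-1}\log(1/\e)\log^2k$ up to universal factors. The proof rests on a quantitative theorem on symmetric finite representability of $\ell^p$ in rearrangement invariant spaces on $(0,\infty)$. If the blocks have to be successive, then for small fixed $\e$ the number of vectors is at least a tower of twos of height $ck^{1/3}$, even for a $1$-unconditional norm that differs from the Euclidean one by less than one percent.
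\end{abstract}

\maketitle

\section{Introduction.}
\label{Intro}

In 1976, Krivine \cite{Kriv} discovered that one of the classical sequence spaces can be found, locally and almost isometrically, among the blocks of every basic sequence. Together with Dvoretzky's theorem, this result lies at the base of the local theory of Banach spaces (see \cite{MilSch}). The sharp dependence on the dimension in Dvoretzky's theorem was found by Milman in 1971 \cite{Mil}. This paper deals with the corresponding question for Krivine's theorem. We start with the necessary terminology; all spaces are real.

\begin{defin}
Let $1\le p\le\infty$ and $\e>0$. Vectors $u_1,\dots,u_k$ of a normed space form a {\it $(p,\e)$-system} if
$$
(1+\e)^{-1}\|a\|_p\le\Big\|\sum_{j=1}^ka_ju_j\Big\|\le(1+\e)\|a\|_p,\qquad a\in\R^k.
$$
\end{defin}

\begin{defin}
Let $z_1,\dots,z_n$ be linearly independent. Vectors $u_j=\sum_{i\in S_j}\alpha_iz_i$, $j=1,\dots,k$, are {\it disjoint blocks} of $\{z_i\}$ if the sets $S_j$ are pairwise disjoint. They are {\it successive blocks} if $\max S_j<\min S_{j+1}$ for all $j<k$.
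\end{defin}

The following finite form of Krivine's theorem goes back to Rosenthal \cite{Ros} (see also \cite{ORS}). It is usually stated under a bound for the basis constant, which one removes by a preliminary blocking.

\begin{theor}\label{Th:Krivine}
For all $k\in\mathbb N$ and $\e>0$ there is $n$ such that any $n$ linearly independent vectors of any normed space have $k$ successive blocks forming a $(p,\e)$-system for some $p\in[1,\infty]$.
\end{theor}

Denote by $N_s(k,\e)$ the least such $n$, and by $N_d(k,\e)$ the least $n$ that suffices when the blocks are only required to be disjoint. The second number is the natural one in Banach lattices and in the finite-dimensional theory, where a basis has no preferred order.

The proofs of Theorem \ref{Th:Krivine} use Ramsey's theorem and compactness. Effective versions were obtained by Amir and Milman \cite{AM80,AM85}; see also \cite[Chapter~10]{MilSch}, Gowers \cite{Gow} and, for quasi-normed spaces, Litvak \cite{Lit}. In particular, if $\{z_i\}_{i=1}^n$ is already known to be $C$-equivalent to the unit vector basis of $\ell^p_n$, then one finds a $(p,\e)$-system of $k$ disjoint blocks with $k$ a power of $n$, the exponent depending on $C$, $p$ and $\e$. In another direction, Alon and Milman \cite{AlM} proved that every $n$-dimensional space has a subspace of dimension $\exp(c(\e)\sqrt{\log n})$ that is close to $\ell^2$ or to $\ell^\infty$, but this subspace need not be spanned by blocks of a given basis. To our knowledge, the order of growth of $N_d(k,\e)$ has not been found before. Our main result determines its logarithm with respect to both parameters. Put
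$$
\Lambda(k,\e):=\frac{\log(1/\e)}{\e}\,\log^2k .
$$

\begin{theor}\label{Th:main}
There are universal constants $c,C>0$ such that for every $0<\e\le1/2$ we have:

(i) $N_d(k,\e)\le\exp(C\Lambda(k,\e))$ for all $k\ge2$;

(ii) $N_d(k,\e)\ge\exp(c\Lambda(k,\e))$ for all $k\ge k_0(\e)$, even if only $1$-symmetric sequences $\{z_i\}$ are considered.
\end{theor}

Thus any $n$ linearly independent vectors have about
$$
\exp\Big(c\sqrt{\frac{\e\log n}{\log(1/\e)}}\Big)
$$
disjoint blocks forming a $(p,\e)$-system, and for large $n$ only the constant $c$ can be improved. Nothing is assumed about unconditionality, the basis constant, type or cotype. The order $\sqrt{\log n}$ of the exponent remains optimal if one is content with an arbitrarily large fixed equivalence constant (Proposition \ref{Prop:Orlicz}).

Disjoint blocks of a $1$-symmetric sequence can be made successive by a permutation, so for such sequences Theorem \ref{Th:main} answers both questions. In general the two numbers are very far apart. Let $\tw(0)=1$ and $\tw(h+1)=2^{\tw(h)}$.

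\begin{theor}\label{Th:tower}
For every sufficiently large $k$ there exist $n\ge\tw(\lfloor k^{1/3}/28\rfloor)$ and a $1$-unconditional norm on $\R^n$ satisfying
$$
\tfrac{299}{300}\|x\|_2\le\|x\|\le\|x\|_2,\qquad x\in\R^n,
$$
such that no $k$ successive blocks of the unit vector basis form a $(p,10^{-3})$-system for any $p$. In particular, $N_s(k,10^{-3})>\tw(\lfloor k^{1/3}/28\rfloor)$.
\end{theor}

Hence no fixed number of exponentiations bounds $n$ in Theorem \ref{Th:Krivine}: a tower-type loss, of the kind that Ramsey's theorem causes, is unavoidable. We do not determine the exact growth of $N_s$.

Our starting point is the paper of Astashkin \cite{A-21}, which describes the set of $p$ such that $\ell^p$ is finitely represented by disjoint equimeasurable functions in a separable rearrangement invariant space on $(0,\infty)$ of fundamental type (see also \cite{A-seq,AC}). There, as in Lemberg's proof of Krivine's theorem \cite{Lem}, such functions come from approximate eigenvectors of a doubling operator. We need a version in which the number of scales used by these functions is controlled independently of the space.

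\begin{theor}\label{Th:ri}
Let $k\ge2$ and $0<\e\le1/2$. There is an integer $R\le\exp(C\Lambda(k,\e))$, where $C$ is universal, with the following property. For every rearrangement invariant space $X$ on $(0,\infty)$ there exist $p\in[1,\infty]$ and a nonincreasing function $f$ with
$$
\chi_{(0,1]}\le f\le\chi_{(0,R]}
$$
such that any $k$ pairwise disjoint functions equimeasurable with $f/\|f\|_X$ form a $(p,\e)$-system in $X$.
\end{theor}

This is proved in Section \ref{Sec:ri}. The function $f$ is a truncated dilation of one explicit function, and both the dilation and $p$ are selected by a maximum principle. In Sections \ref{Sec:gauss} and \ref{Sec:upper} we show that a sequence without disjoint $(\infty,\e)$-systems contains, on disjoint random blocks, a large enough piece of some rearrangement invariant space. The use of random blocks and concentration of measure follows \cite{AM85,Gow}; the new point is that concentration is obtained without any hypothesis on the sequence. Section \ref{Sec:lower} contains the examples for Theorem \ref{Th:main}(ii). In the concluding Section \ref{Sec:tower} we prove Theorem \ref{Th:tower} by adapting the stepping-up construction of Erd\H os and Hajnal (see \cite[\S\,4.7]{GRS}) to probability measures.

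\section{Preliminaries.}

Throughout, $\log$ is the natural logarithm, $|A|$ is the cardinality of a finite set $A$, and $\mes$ is the Lebesgue measure. The letters $c,C$ denote positive universal constants, which may vary from line to line.

\subsection{Rearrangement invariant spaces.}
\label{prel1}
Let $x^*$ denote the nonincreasing rearrangement of $|x|$. A Banach function lattice $X$ on an interval is {\it rearrangement invariant} (r.i.) if $x^*\le y^*$ and $y\in X$ imply $x\in X$ and $\|x\|_X\le\|y\|_X$. As in \cite{A-21,LT2}, r.i. spaces are assumed to be separable or to have the Fatou property. The {\it fundamental function} of $X$ is $\phi_X(t)=\|\chi_{(0,t)}\|_X$; clearly $x^*(t)\phi_X(t)\le\|x\|_X$.

We use the following standard facts about r.i. spaces on $(0,\infty)$ (see \cite[\S\,II.4]{KPS}). We have $L^1\cap L^\infty\subset X$, the dilation $x(t)\mapsto x(t/\tau)$ has norm at most $\max(1,\tau)$, and
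\begin{equation}\label{HLP}
\int_0^tx^*\le\int_0^ty^*\ \text{ for all }t>0\quad\Longrightarrow\quad\|x\|_X\le\|y\|_X.
\end{equation}
An r.i. norm with the Fatou property on a bounded interval $I=(0,l)$ extends to such a norm on $(0,\infty)$ by the formula $\|x\|:=\|x^*\chi_I\|$.

\subsection{The $\ell^p$-norm as a function of $1/p$.}
If $(\mu_j)_{j=1}^k$ is a probability vector, then the concavity of $\log^2(ex)$ on $[1,\infty)$ gives
\begin{equation}\label{entropy}
\sum_j\mu_j\log^2(1/\mu_j)\le\log^2(ek)
\end{equation}
(zero terms are omitted). For $0\ne a\in\R^k$ put $\varphi_a(\theta):=\log\|a\|_{1/\theta}$, $\theta\ge0$. This function is continuous. If $\theta>0$ and $\mu_j=|a_j|^{1/\theta}/\sum_i|a_i|^{1/\theta}$, differentiation shows that $\varphi_a'(\theta)$ is the mean, and $\theta\varphi_a''(\theta)$ is the variance, of $\log(1/\mu_j)$ with respect to $(\mu_j)$. Therefore
\begin{equation}\label{phi}
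0\le\varphi_a'(\theta)\le\log k,\qquad0\le\varphi_a''(\theta)\le\theta^{-1}\log^2(ek).
\end{equation}

\subsection{Sums of independent random vectors.}
By $r_1,r_2,\dots$ we denote independent random signs. We use freely Khintchine's inequality, symmetrization, the contraction principle and the comparison $\E\|\sum r_iv_i\|\le\sqrt{\pi/2}\,\E\|\sum g_iv_i\|$ with standard Gaussian variables $g_i$ (see \cite[Chapters 4 and 6]{LeT}). The comparison theorem \cite[Theorem~4.12]{LeT} gives, for $\delta_i\in\{0,1\}$,
\begin{equation}\label{contr}
\E\sup_{\|\xi\|\le1}\Big|\sum_ir_i\delta_i|\xi(v_i)|\Big|\le2\,\E\Big\|\sum_ir_iv_i\Big\|.
\end{equation}
Here and below $\xi$ stands for a linear functional. For a centered Gaussian vector $G$, the bound $\E\|G\|^2\le3(\E\|G\|)^2$, the Paley--Zygmund inequality and Gaussian concentration yield
\begin{equation}\label{gauss}
\PP\big\{\|G\|\ge\tfrac12\E\|G\|\big\}\ge\tfrac1{12},\qquad
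\E\big(\|G\|-u\,\E\|G\|\big)_+\le Ce^{-cu^2}\E\|G\|,\quad u>0.
\end{equation}

Finally, we need Talagrand's inequality \cite{Tal96} in the form given by Klein and Rio \cite[Theorems 1.1 and 1.2]{KR}. Let $V_i$ be independent mean zero random vectors in a finite-dimensional normed space, with $\|V_i\|\le b$ and $\sum_i\E\,\xi(V_i)^2\le\sigma^2$ whenever $\|\xi\|\le1$. Then $S=\|\sum_iV_i\|$ satisfies
\begin{equation}\label{talagrand}
\PP\{|S-\E S|>t\}\le2\exp\Big(-\frac{ct^2}{\sigma^2+b\,\E S+bt}\Big),\qquad t>0.
\end{equation}

\section{Symmetric representability of $\ell^p_k$ on an interval of controlled length.}
\label{Sec:ri}

\begin{proof}[Proof of Theorem \ref{Th:ri}]
Replacing $\e$ by $c\e$ changes $\Lambda(k,\e)$ by a bounded factor. So it suffices to obtain a $(p,C\e)$-system for all small $\e$. Put $L=\log(ek)$, $B=64L^2/\e$, $T=B\log(1+2/\e)$, and
$$
\theta(t):=\min\big\{2,\ \e(e^{t/B}-1)_+\big\},\qquad\psi(t):=\int_{-\infty}^t\theta(u)\,du,\qquad t\in\R.
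$$
The function $\psi$ is convex, vanishes for $t\le0$, and satisfies $\psi(t)\ge2(t-T)$. Since $0\le\theta'\le(\theta+\e)/B\le3/B$ a.e., Taylor's formula gives
\begin{align}
\psi(t+h)&\le\psi(t)+h\theta(t)+(\theta(t)+\e)h^2/B,&&|h|\le B/2,\label{psi1}\\
\psi(t+h)&\le\psi(t)+h\theta(t)+2h^2/B,&&h\in\R.\label{psi2}
\end{align}

{\it Step 1. The choice of the dilation.} The functions
$$
f_\tau(s):=\exp(-\psi(\log s-\tau)),\qquad s>0,\ \tau\in\R,
$$
are dilations of one another and belong to $L^1\cap L^\infty$. Hence $\Gamma(\tau):=\log\|f_\tau\|_X$ is nondecreasing and $1$-Lipschitz. The difference $\Gamma-\psi$ is therefore nondecreasing on $(-\infty,0]$ and nonincreasing on the half-line where $\theta\ge1$. It attains its global maximum at a point $\tau\in[0,T]$ with $\theta_0:=\theta(\tau)\le1$. Set
$$
p:=1/\theta_0,\quad f:=f_\tau,\quad y(s):=\theta(\log s-\tau)-\theta_0,\quad\kappa:=(\theta_0+\e)/B,
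$$
and multiply the norm of $X$ by a constant so that $\|f\|_X=1$.

Let $|h|\le B/2$. By the maximality of $\tau$ and \eqref{psi1},
$$
\|f_{\tau+h}\|_X\le\exp(h\theta_0+\kappa h^2).
$$
On the other hand, \eqref{psi1} at the point $\log s-\tau$, with $-h$ in place of $h$, gives
$$
f_{\tau+h}\ge f\exp\big(h\theta_0-\kappa h^2+(h-h^2/B)y\big).
$$
Every $b\in[-B/4,B/4]$ can be written as $h-h^2/B$ with $|h|\le2|b|$. Consequently,
\begin{equation*}
\|fe^{by}\|_X\le e^{8\kappa b^2},\qquad|b|\le B/4.
\end{equation*}
Put $\lambda=\kappa^{-1/2}$. Since $\e/B\le\kappa\le2/B$, we have $L\le\lambda\le B/8$ and $8\kappa L^2\le\e$. Thus
\begin{equation}\label{conc}
\|fe^{by}\|_X\le e^{\e}\quad\text{for }|b|\le L,\qquad\|fe^{2\lambda|y|}\|_X\le C.
\end{equation}
Let now $F=\sum_{j=1}^ka_jf^{(j)}$, where $f^{(j)}\ge0$ are disjoint and equimeasurable with $f$, $a_j\ge0$ and $\|a\|_p=1$.

\smallskip
{\it Step 2. The upper estimate.} Fix $s>0$ and write $y=y(s)$, $\theta=\theta_0+y$. We claim that
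\begin{equation}\label{pointwise}
F^*(s)\le\|a\|_{1/\theta}\,f(s).
\end{equation}
If $\theta=0$, then $f(s)=1=\|f\|_\infty$ and this is clear. Otherwise, the convexity of $\psi$ gives $f(s')\le f(s)(s/s')^\theta$ for all $s'>0$, whence $\mes\{f>u\}\le s(f(s)/u)^{1/\theta}$ for $u>0$. Summing over $j$ we get $\mes\{F>u\}\le s(\|a\|_{1/\theta}f(s)/u)^{1/\theta}$, and \eqref{pointwise} follows.

Next, there is $b\in[0,L]$, independent of $s$, such that
\begin{equation}\label{majorant}
\|a\|_{1/\theta}\le e^{by}+\e e^{2\lambda|y|}.
\end{equation}
Indeed, $\varphi_a(\theta_0)=0$, and so $\|a\|_{1/\theta}\le e^{L|y|}$ by \eqref{phi}. If $\theta_0\le\e$, then $L/\lambda\le\e$, and we may take $b=0$ because $e^{L|y|}\le1+(L/\lambda)e^{\lambda|y|}$. If $\theta_0>\e$, take $b=\varphi_a'(\theta_0)$. Integrating the second inequality in \eqref{phi} twice, we find
$$
0\le\Delta:=\varphi_a(\theta)-by\le L^2\big(\theta\log(\theta/\theta_0)-y\big)\le L^2y^2/\theta_0 .
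$$
Since $y^2\le\kappa e^{\lambda|y|}$ and $L^2\kappa/\theta_0\le2L^2/B\le\e$, it follows that
$$
\|a\|_{1/\theta}-e^{by}=\|a\|_{1/\theta}(1-e^{-\Delta})\le\Delta e^{L|y|}\le\e e^{2\lambda|y|}.
$$
This proves \eqref{majorant}. Combining \eqref{conc}, \eqref{pointwise} and \eqref{majorant}, we obtain $\|F\|_X\le1+C\e$.

\smallskip
{\it Step 3. The lower estimate.} If $p=\infty$, then $\|F\|_X\ge1$. Let $p<\infty$. Omit the zero coefficients and put $\mu_j=a_j^p=e^{-h_j}$. The function $g(s):=\sum_j\mu_ja_jf(\mu_js)$ is nonincreasing and, as $\sum\mu_j=1$,
$$
\int_0^tg=\sum_ja_j\int_0^{\mu_jt}f\le\int_0^tF^*,\qquad t>0.
$$
Hence $\|F\|_X\ge\|g\|_X$ by \eqref{HLP}. From \eqref{psi2} and $a_j=e^{-\theta_0h_j}$ we get
$$
a_jf(\mu_js)\ge f(s)\exp\big(h_jy(s)-2h_j^2/B\big).
$$
By Jensen's inequality and \eqref{entropy}, $g\ge e^{-\e}fe^{by}$, where $b=\sum\mu_jh_j\in[0,L]$. Finally, $e^{by}+e^{-by}\ge2$, so \eqref{conc} yields
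$$
\|F\|_X\ge e^{-\e}\big(2-\|fe^{-by}\|_X\big)\ge1-C\e.
$$

{\it Step 4. Truncation.} We have $f=1$ on $(0,1]$, so that $\phi_X(1)\le1$, and also $f(s)\le e^{4T}s^{-2}$. For $R=1+\lceil ke^{4T}/\e\rceil$ this gives
$$
\|f\chi_{(R,\infty)}\|_X\le\sum_{i\ge R}f(i)\le\e/k.
$$
Thus replacing $f$ by $f\chi_{(0,R]}$ changes $\|F\|_X$ and $\|f\|_X$ by at most $\e$. Since $\log R\le C\Lambda(k,\e)$, the proof is complete.
\end{proof}

\section{Gaussian blocks of sequences without disjoint copies of $\ell^\infty_k$.}
\label{Sec:gauss}

In this section $k\ge2$, $0<\e\le1/2$ and $K\ge2$ are fixed. The first lemma is essentially due to Alon and Milman \cite{AlM}. We include a proof, which combines the random selection of Talagrand \cite{Tal95} with the blocking argument of James \cite{Jam}, because we need the form of the resulting vectors.

\begin{lemma}\label{L:infty}
There is an integer $\nu\le\exp(C\e^{-1}\log k\log K)$ with the following property. If $\|v_i\|\ge1$ for $i=1,\dots,\nu$ and $\E\|\sum_{i=1}^\nu r_iv_i\|\le8K$, then there exist pairwise disjoint sets $S_1,\dots,S_k$ and vectors $x_j=\sum_{i\in S_j}c_iv_i$ with $|c_i|\le1$ such that
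\begin{equation}\label{linfty}
(1-\e/4)\|a\|_\infty\le\Big\|\sum_{j=1}^ka_jx_j\Big\|\le(1+\e/4)\|a\|_\infty,\qquad a\in\R^k.
\end{equation}
\end{lemma}

\begin{proof}
Let $l$ be the least integer with $(1+\e/4)^l>96K$, and let $\nu=100k^{2l}$. For $S\subset\{1,\dots,\nu\}$ put
$$
w(S):=\max_{\pm}\Big\|\sum_{i\in S}\pm v_i\Big\|=\sup_{\|\xi\|\le1}\sum_{i\in S}|\xi(v_i)|.
$$
By the Cauchy--Schwarz and Khintchine inequalities, $w(\{1,\dots,\nu\})\le16K\sqrt\nu$. Form a random set $S$ by retaining each index independently with probability $\nu^{-1/2}$. Symmetrization and \eqref{contr} give $\E\,w(S)\le16K+32K$. Also $\PP\{|S|<\sqrt\nu/2\}\le4/\sqrt\nu<1/2$ by Chebyshev's inequality. Hence there is a set of cardinality $k^l$ on which $w\le96K$.

Split this set into $k$ equal parts, pass to a part with the least value of $w$, and repeat. After $l$ steps we reach a singleton, for which $w\ge1$. So at some step a set $S$ is split into parts $S_1,\dots,S_k$ with $w(S)\le(1+\e/4)\min_jw(S_j)$. Let $x_j$ be a signed sum over $S_j$ of maximal norm, divided by $w(S_j)$. Then $\|x_j\|=1$, and the upper estimate in \eqref{linfty} holds by convexity. If $|a_i|=\|a\|_\infty$, the lower estimate follows from
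\[
\Big\|\sum_ja_jx_j\Big\|\ge2|a_i|-\Big\|a_ix_i-\sum_{j\ne i}a_jx_j\Big\|.\qedhere
\]
\end{proof}

With $\nu$ as in Lemma \ref{L:infty}, set
\begin{equation}\label{param}
\rho:=\frac{\e}{64k^2K\nu},\qquad s:=\lceil4\nu\rho^{-2}\rceil,\qquad d:=4\nu.
\end{equation}
Let $m\ge s$ and let $z_1,\dots,z_{md}$ be linearly independent. Divide these vectors into $m$ groups of $d$, denote the spans of the groups by $Z_1,\dots,Z_m$, and let $Z=Z_1+\dots+Z_m$.

\begin{prop}\label{Prop:gauss}
Suppose that no $k$ disjoint blocks of $\{z_i\}$ form an $(\infty,\e)$-system. Then there are independent nonzero centered Gaussian vectors $G_i\in Z_i$, $i=1,\dots,m$, such that
\begin{align}
\sum_{i=1}^m\E\,\xi(G_i)^2&\le\|\xi\|^2&&\text{for all }\xi\in Z^*,\label{weak}\\
\E\Big\|\sum_{i\in A}G_i\Big\|&\ge K\sqrt{|A|/m}&&\text{for all }A\subset\{1,\dots,m\}\text{ with }|A|\ge s.\label{strong}
\end{align}
\end{prop}

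\begin{proof}
We use a block version of John's position. Let $H$ be the orthogonal sum of $d$-dimensional Euclidean spaces $H_1,\dots,H_m$, with the projections $P_i$. Among the operators $T:H\to Z$ with $\|T\|\le1$ and $T(H_i)\subset Z_i$ for all $i$, choose one with maximal $|\det T|$. It is invertible. Let $G_i$ be the images under $T$ of independent standard Gaussian vectors of $H_i$. Then \eqref{weak} holds, since its left-hand side equals $\|T^*\xi\|_2^2$.

If $V=V_1\oplus\dots\oplus V_m$ with subspaces $V_i\subset H_i$, then
\begin{equation}\label{john}
\|T|_V\|^2\ge\frac{\dim V}{md}.
\end{equation}
Indeed, let $P_V$ be the orthogonal projection onto $V$. For $t>0$ the operator $T(\mathrm{Id}+tP_V)^{1/2}$ maps each $H_i$ into $Z_i$. Passing to the adjoint, we see that its squared norm is at most $1+t\|T|_V\|^2$. By maximality, $(1+t)^{\dim V}\le(1+t\|T|_V\|^2)^{md}$, and it remains to let $t\to0$.

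Suppose that \eqref{strong} fails for some $A$ with $|A|\ge s$. Put $\alpha=\sqrt{|A|/m}$ and $H_A=\bigoplus_{i\in A}H_i$. By the contraction principle and comparison with Gaussian sums,
\begin{equation}\label{orth}
\E\Big\|\sum_jr_jTw_j\Big\|\le2K\alpha\max_j\|w_j\|_2\quad\text{for every orthogonal family }\{w_j\}\subset H_A.
\end{equation}

We choose unit vectors $h_1,\dots,h_{2\nu}\in H_A$ inductively, and write $B_j=\{i:\|P_ih_j\|_2>\rho\}$, so that $|B_j|\le\rho^{-2}$. At step $j$, for $i\in A\setminus(B_1\cup\dots\cup B_{j-1})$ let $V_i$ be the orthogonal complement of $P_ih_1,\dots,P_ih_{j-1}$ in $H_i$, and for the other $i$ let $V_i=\{0\}$. By \eqref{param}, $\dim V\ge|A|d/4$. So \eqref{john} provides a unit vector $h_j\in V$ with $\|Th_j\|\ge\alpha/2$.

Put $h_j'=\sum_{i\in B_j}P_ih_j$ and $h_j''=h_j-h_j'$. By construction, the sets $B_j$ are pairwise disjoint, and each of the families $\{h_j'\}$ and $\{h_j''\}$ is orthogonal. One of the two families contains $\nu$ vectors $w$ with $\|Tw\|\ge\alpha/4$. In view of \eqref{orth}, Lemma \ref{L:infty} applies to the corresponding vectors $4Tw/\alpha$ and gives $x_1,\dots,x_k$ satisfying \eqref{linfty}. If the family in question is $\{h_j'\}$, these are disjoint blocks of $\{z_i\}$, contrary to the hypothesis.

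Otherwise $x_j=Ty_j$, where $y_j\in H_A$ and $\|P_iy_j\|_2\le4\nu\rho/\alpha$ for all $i$. Such vectors can be made disjoint at a small cost. Place each $i\in A$, independently and uniformly, into one of $k$ sets $A_1,\dots,A_k$, and put
$$
\tilde x_j:=k\sum_{i\in A_j}TP_iy_j .
$$
Then $\E\tilde x_j=x_j$. By symmetrization, contraction and \eqref{orth},
$$
\E\sum_{j=1}^k\|\tilde x_j-x_j\|\le2k\sum_{j=1}^k\E\Big\|\sum_{i\in A}r_iTP_iy_j\Big\|\le16k^2K\nu\rho=\frac\e4 .
$$
For some partition, therefore, the disjoint blocks $\tilde x_j$ satisfy \eqref{linfty} with $\e/2$ in place of $\e/4$. They form an $(\infty,\e)$-system, which is again a contradiction.
\end{proof}

\section{The upper estimate for disjoint blocks.}
\label{Sec:upper}

\begin{proof}[Proof of Theorem \ref{Th:main}(i)]
As before, it suffices to find a $(p,C\e)$-system for small $\e$. Let $K=(k/\e)^q$, where $q\ge1$ is a universal constant to be chosen at the end; the constants $c,C$ below do not depend on $q$. Take $R$ from Theorem \ref{Th:ri} and $\nu,s,d$ from Section \ref{Sec:gauss}, and put $m=48kRs$, $n=md$. Since $\log(k/\e)\le C\log k\log(1/\e)$, we have
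\begin{equation}\label{size}
\log m\le\log n\le Cq\Lambda(k,\e)\le Cq(k/\e)^2.
\end{equation}
Let $z_1,\dots,z_n$ be linearly independent. We may assume that no $k$ disjoint blocks form an $(\infty,\e)$-system, and so we have the vectors $G_i$ of Proposition \ref{Prop:gauss}.

Let $\beta>0$ be a median of the numbers $\E\|G_i\|$. Thus both sets $J_-=\{i:\E\|G_i\|\le\beta\}$ and $J_+=\{i:\E\|G_i\|\ge\beta\}$ have at least $m/2$ elements. By \eqref{gauss}, there is $b\in[\beta,C\beta\log m]$ such that the truncated vectors
$$
Y_i:=G_i\min\{1,b/\|G_i\|\}
$$
satisfy $\sum_{i\in J_-}\E\|G_i-Y_i\|\le\beta$. The vectors $Y_i\in Z_i$ are independent and symmetric, $\|Y_i\|\le b$, and \eqref{weak} remains true for them.

Let $U_1,\dots,U_m$ be uniformly distributed on $I=(0,kR)$, independent of each other and of the $Y_i$. Define
$$
\|F\|_X:=\E\Big\|\sum_{i=1}^mF(U_i)Y_i\Big\|,\qquad F\in L^1(I).
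$$
By symmetry and the contraction principle, this is an r.i. norm. It is equivalent to the $L^1$-norm, and hence has the Fatou property. We extend it to $(0,\infty)$ as in Subsection \ref{prel1}. Let us show that
\begin{equation}\label{fund}
\phi_X(t)\ge2K\beta\quad\text{and}\quad\phi_X(t)\ge\frac K8\sqrt{\frac t{kR}},\qquad1\le t\le kR.
\end{equation}

Put $\delta=t/(kR)$, so that $\delta m\ge48s$. By \eqref{gauss}, the number of $i\in J_+$ with $U_i<t$ and $\|Y_i\|\ge\beta/2$ has mean at least $\delta m/24\ge2s$. By Chebyshev's inequality, it is at least $s\ge\nu$ with probability at least $1/2$. According to Lemma \ref{L:infty} and our assumption, any $\nu$ disjoint blocks $v_i$ with $\|v_i\|\ge\beta/2$ satisfy $\E\|\sum r_iv_i\|>4K\beta$. Since the $Y_i$ are symmetric, this gives the first inequality in \eqref{fund}. Similarly, with probability at least $1/2$ the set $\{i\in J_-:U_i<t\}$ has at least $\delta m/4\ge s$ elements. Conditioning on the $U_i$ and using \eqref{strong}, we get
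$$
\phi_X(t)\ge\E\Big\|\sum_{i\in J_-,\,U_i<t}Y_i\Big\|\ge\E\Big\|\sum_{i\in J_-,\,U_i<t}G_i\Big\|-\beta\ge\frac K4\sqrt\delta-\beta.
$$
As $\beta\le\phi_X(t)$, the second inequality in \eqref{fund} follows.

Now apply Theorem \ref{Th:ri} to $X$. It gives a $(p,\e)$-system $f_1,\dots,f_k$ of disjoint equimeasurable functions, which we can place in $I$. Let $F$ belong to their span, with $\|F\|_X=1$. Then $F^*$ is constant on $(0,1)$, so $F^*(t)\le1/\phi_X(\max(1,t))$. By \eqref{fund} and \eqref{weak},
$$
\|F(U_i)Y_i\|\le\frac b{2K\beta}\le\frac{C\log m}K
$$
and, for $\|\xi\|\le1$,
$$
\sum_i\E\,\xi(F(U_i)Y_i)^2\le\frac1{kR}\int_IF^2\le\frac{64(1+\log(kR))}{K^2}\le\frac{C\log m}K.
$$
Therefore, by \eqref{talagrand} and \eqref{size},
$$
\PP\Big\{\Big|\,\Big\|\sum_iF(U_i)Y_i\Big\|-1\Big|>\e\Big\}\le2\exp\Big(-\frac{c\e^2K}{\log m}\Big)\le2\exp\Big(-\frac cq\Big(\frac k\e\Big)^{q-4}\Big).
$$
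Since $k/\e\ge4$, a large universal $q$ makes the right-hand side smaller than $(3/\e)^{-k}$. The unit sphere of the span of $f_1,\dots,f_k$ has an $\e$-net of cardinality at most $(3/\e)^k$. Hence for some realization of the $U_i$ and $Y_i$ the linear map $F\mapsto\sum_iF(U_i)Y_i$ preserves norms to within $\e$ on the net, and thus to within $C\e$ on the whole sphere. The vectors
$$
u_j:=\sum_{i=1}^mf_j(U_i)Y_i,\qquad j=1,\dots,k,
$$
then form a $(p,C\e)$-system. They are disjoint blocks, because $Y_i\in Z_i$ and for each $i$ at most one of the numbers $f_j(U_i)$ is nonzero. By \eqref{size}, the proof is complete.
\end{proof}

\section{Lower estimates in Orlicz spaces and for sums of $\ell^p$-norms.}
\label{Sec:lower}

Here we prove Theorem \ref{Th:main}(ii). Proposition \ref{Prop:Orlicz} covers the range $10^{-5}\le\e\le1/2$, and Proposition \ref{Prop:sum} the range $\e\le10^{-5}$. Both examples are $1$-symmetric.

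\subsection{Orlicz spaces.}

\begin{prop}\label{Prop:Orlicz}
For every $n$ there is an Orlicz norm on $\R^n$ with the following property. If $k$ exceeds a universal constant and disjoint vectors $x_1,\dots,x_k$ satisfy
$$
D^{-1}\|a\|_p\le\Big\|\sum_{j=1}^ka_jx_j\Big\|\le\|a\|_p,\qquad a\in\R^k,
$$
for some $p\in[1,\infty]$, then $\log D\ge c\log^2k/\log n$. Consequently, for such $k$ and all $\e>0$,
$$
\log N_d(k,\e)\ge\frac{c\log^2k}{\log(1+\e)}.
$$
\end{prop}

\begin{proof}
Let $B=4\log n$ and consider the Luxemburg norm generated by the convex function
$$
N(t):=\max_{0\le v\le1}t^{2-v}e^{-Bv^2/2}.
$$
We have $N(1)=1$, $N(t)\le t$ on $[0,1]$, $N(\lambda t)\le\lambda^2N(t)$ for $\lambda\ge1$, and
\begin{equation}\label{orlicz}
\log N(e^{-u})=-2u+u^2/(2B),\qquad0\le u\le B.
\end{equation}
We may assume that $k=l^2$ with an integer $l$. Note that $k\le n$. Put $\theta=1/p$ and $\Phi(t)=\sum_{j}\sum_iN(t|x_j(i)|)$. Applying the hypothesis to single vectors, to the sum of all of them, and to $l$ disjoint groups of $l$ vectors, we obtain
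$$
\Phi(1)\le k\le\Phi(D),\qquad\Phi(k^{-\theta})\le1,\qquad\Phi(Dl^{-\theta})\ge l.
$$
In particular, $k\le D^2k^{2\theta}$. If $\theta\le1/4$, then $D\ge k^{1/4}$, which is enough.

Let $\theta>1/4$ and $\gamma=(\theta\log l)^2/(2B)$. Then $c\log^2k/\log n\le\gamma\le\log n$. By \eqref{orlicz},
$$
N(l^{-\theta}t)=e^{-\gamma}\sqrt{N(t)N(k^{-\theta}t)},\qquad n^{-3}\le t\le1.
$$
All coordinates of the $x_j$ have modulus at most $1$, and those smaller than $n^{-3}$ contribute at most $n^{-2}$ to $\Phi(l^{-\theta})$. So the Cauchy--Schwarz inequality gives
$$
lD^{-2}\le\Phi(l^{-\theta})\le le^{-\gamma}+n^{-2}.
$$
For large $n$ we have $e^{-\gamma/2}-e^{-\gamma}\ge\gamma e^{-\gamma}/2\ge n^{-2}$. Hence $\log D\ge\gamma/4$.
\end{proof}

\subsection{Sums of $\ell^p$-norms.}

The next example shows that the factor $\log(1/\e)$ is also necessary.

\begin{prop}\label{Prop:sum}
Let $0<\e\le10^{-5}$ and $k\ge k_0(\e)$. There are $n\ge\exp(c\Lambda(k,\e))$ and a $1$-symmetric norm on $\R^n$ in which no $k$ disjoint vectors form a $(p,\e)$-system for any $p$.
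\end{prop}

\begin{proof}
The symbols $O$ and $o$ refer to $k\to\infty$ and may depend on $\e$ only. Put
$$
M=\Big\lfloor\frac{\log k}{300\sqrt\e}\Big\rfloor,\quad i_0=\lceil\e^{1/4}M\rceil,\quad\theta_i=\frac{i^2}{2M^2},\quad\Delta_i=\theta_{i+1}-\theta_i,\quad b_i=\sum_{j=i_0}^i\frac1{\Delta_j},
$$
with $b_{i_0-1}=0$. Then $\sqrt\e/2\le\theta_i\le1/2$ for $i_0\le i\le M$, and $b_{M-1}=(\frac14+o(1))M^2\log(1/\e)$. Thus $n:=\lfloor e^{b_{M-1}}\rfloor$ has the required size. Define $w_{i_0}=1$, $w_{i+1}=w_ie^{-b_i\Delta_i}$, and
$$
\|x\|:=\sum_{i=i_0}^M\rho_i(x),\qquad\rho_i(x):=w_i\|x\|_{1/\theta_i},\qquad x\in\R^n.
$$

First, no single summand can dominate:
\begin{equation}\label{spread}
\rho_i(x)\le\tfrac34\|x\|\qquad\text{for all }x\text{ and }i.
\end{equation}
To see this, let $x\ne0$ and $t=\varphi_x'(\theta_i)$. By \eqref{phi}, $0\le t\le b_{M-1}$ and $\varphi_x$ is convex. If $i<M$ and $t\ge b_{i-1}$, then $\rho_{i+1}(x)/\rho_i(x)\ge e^{(t-b_i)\Delta_i}\ge e^{-1}$. Otherwise $i>i_0$ and $t\le b_{i-1}$, whence $\rho_{i-1}(x)\ge\rho_i(x)$. In both cases \eqref{spread} follows.

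Suppose that disjoint vectors $x_1,\dots,x_k$ form a $(p,\e)$-system, and put $\theta=1/p$. Since $\sum_j\rho_i(x_j)^{1/\theta_i}\le(2k^\theta)^{1/\theta_i}$, for each $i$ the inequality
\begin{equation}\label{markov}
\rho_i(x_j)\le4Mk^{\theta-\theta_i}
\end{equation}
fails for at most $k/(2M)$ indices $j$. So at least $k/2$ of the vectors satisfy \eqref{markov} for all $i$. The set $J=\{i\in[i_0,M]:|\theta_i-\theta|\le M^{-1/2}\}$ has $O(\sqrt M)$ elements. Moreover, $|\log\rho_i(x_j)|=O(M^2)$, because $1/2\le\|x_j\|\le2$ and any two of the norms $\rho_i$ differ by a factor at most $e^{2b_{M-1}}$. Hence, when rounded to within $1/M$, the tuples $(\log\rho_i(x_j))_{i\in J}$ take at most $\exp(O(\sqrt M\log M))=k^{o(1)}$ values. We can therefore keep at least $\sqrt k$ vectors that satisfy \eqref{markov} and have, for each $i\in J$, the same value of $\rho_i$ up to a factor $e^{1/M}$.

Let $s=\lfloor k^{1/5}\rfloor$. Choose disjoint sets $S,S'$ of retained indices with $|S|=s$, $|S'|=s^2$, and put
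$$
u=s^{-\theta}\sum_{j\in S}x_j,\qquad v=s^{-2\theta}\sum_{j\in S'}x_j .
$$
Then
\begin{equation}\label{uv}
\|u\|,\|v\|\ge(1+\e)^{-1},\qquad\|u+v\|\le2^\theta(1+\e).
\end{equation}
If $i\notin J$, both $\rho_i(u)$ and $\rho_i(v)$ are at most $4Ms^{-1/\sqrt M}$: use $\rho_i(x_j)\le2$ when $\theta_i<\theta$, and \eqref{markov} when $\theta_i>\theta$. So these indices contribute $o(1)$ to $\|u\|+\|v\|$. In particular, $J\ne\varnothing$ and $\theta\ge\sqrt\e/2-o(1)$.

For $i\in J$ we have $\rho_i(v)=(1+o(1))s^{\theta_i-\theta}\rho_i(u)$ and $\Delta_i=(1+o(1))\sqrt{2\theta}/M$. Thus all $i\in J$, with at most one exception, satisfy $|\theta_i-\theta|\ge\sqrt\theta/(2M)$. As $\log s=(60+o(1))\sqrt\e M$, for these $i$ and large $k$
\begin{equation}\label{tilt}
\big|\log\big(\rho_i(v)/\rho_i(u)\big)\big|\ge20\sqrt{\e\theta_i}.
\end{equation}
Now, if $\alpha,\beta>0$, $|\log(\alpha/\beta)|=2t$ and $q\ge2$, then
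$$
(\alpha^q+\beta^q)^{1/q}=2^{1/q}\,\frac{\alpha+\beta}2\cdot\frac{(\cosh qt)^{1/q}}{\cosh t}.
$$
The logarithmic derivative in $t$ of the last factor is $\tanh qt-\tanh t$. It is nonnegative, and it is at least $qt/5$ when $qt\le1$. So this factor is nondecreasing, and it is at least $1+qt^2/10$ when $qt\le1$. The values $q=1/\theta_i$, $t=10\sqrt{\e\theta_i}$ satisfy $qt\le10\sqrt2\,\e^{1/4}\le1$. Hence \eqref{tilt} implies
$$
\rho_i(u+v)\ge2^{\theta_i}(1+10\e)\,\frac{\rho_i(u)+\rho_i(v)}2 .
$$
For the exceptional index the same holds without the factor $1+10\e$. Summing over $J$ and using \eqref{spread}, we get
$$
\|u+v\|\ge2^\theta\Big(1+\frac{5\e}2\Big)\frac{\|u\|+\|v\|}2-o(1).
$$
Together with \eqref{uv} this gives $(1+\e)^2\ge1+5\e/2-o(1)$, which is false for large $k$.
\end{proof}

\section{A tower lower bound for successive blocks.}
\label{Sec:tower}

The squares of the coordinates of a Euclidean unit vector form a probability measure. We construct two separated sets of measures, both of which meet the convex hull of every long enough sequence of measures with successive supports. The distance used is
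$$
d(\mu,\nu):=\tfrac12\|\mu-\nu\|_1=\max_S|\mu(S)-\nu(S)|=1-\|\mu\wedge\nu\|_1 .
$$
It does not increase when both measures are pushed forward by the same map.

\subsection{Stepping down measures.}

Fix $h\ge1$ and put $r=12h$. Let $\Omega_0,\dots,\Omega_h$ be linearly ordered sets with
$$
|\Omega_h|=8,\qquad|\Omega_j|=2^{|\Omega_{j+1}|/2}\quad(0\le j<h).
$$
By induction $|\Omega_{h-i}|\ge4\tw(i)$, and so $n:=|\Omega_0|\ge\tw(h)$.

For $j<h$ identify $\Omega_j$ with $\{0,1\}^l$, $l=|\Omega_{j+1}|/2$, ordered lexicographically. A {\it cylinder} is the set of all words with a given prefix. Two cylinders are {\it siblings} if their prefixes have the same length and differ exactly in the last letter. For $\omega\in\Omega_j$ define $\pi_\omega:\Omega_j\to\Omega_{j+1}$ as follows. Given $x\in\Omega_j$, let $i$ be the first position where $x_i\ne\omega_i$, with $i=l$ if $x=\omega$. Then $\pi_\omega(x)$ is the $i$th element of $\Omega_{j+1}$ from the left if $x_i=0$, and the $i$th from the right if $x_i=1$. These maps have three properties, which are immediate from the definition.

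\smallskip
(P1) $\pi_\omega$ is nondecreasing.

(P2) The nonempty fibres of $\pi_\omega$ are $\{\omega\}$ and the siblings of the cylinders containing $\omega$. In particular, of any two siblings at least one lies in a single fibre.

(P3) $\pi_\omega$ and $\pi_{\omega'}$ agree outside the union of one fibre of $\pi_\omega$ and one fibre of $\pi_{\omega'}$. (For $\omega\ne\omega'$ take the two halves of the smallest cylinder containing both words.)
\smallskip

A {\it chain} is a sequence $\omega_j\in\Omega_j$, $0\le j<h$. Given a chain and a probability measure $\mu$ on $\Omega_0$, let $\mu^0=\mu$ and let $\mu^{j+1}$ be the image of $\mu^j$ under $\pi_{\omega_j}$. The mass of the largest atom of $\mu^j$ is nondecreasing in $j$.

We say that $\mu$ has {\it type} I$(s)$ if, for some chain and some $j\le h$, the measure $\mu^j$ is uniform on $s$ points. It has {\it type} II$(t)$ if, for some chain and some $j<h$, all atoms of $\mu^j$ have mass at most $1/(6r)$ and $\mu^j$ is carried by two siblings, the left one having mass $t$. In both cases $j$ is called the {\it depth}. Let $\mathcal A$ be the set of measures of type I$(2r)$ or II$(1/2)$, and $\mathcal B$ the set of measures of type I$(3r)$ or II$(1/3)$.

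\begin{lemma}\label{L:sep}
The distance between $\mathcal A$ and $\mathcal B$ is at least $1/12$.
\end{lemma}

\begin{proof}
Let $\mu$ belong to one of these sets and $\nu$ to the other. Fix for each measure a type, a chain and a depth, the depths being $j$ for $\mu$ and $j'$ for $\nu$. Images of each measure are taken along its own chain. We may assume that $j\le j'$, and that $\mu$ has type I if $j=j'$ and only one of the two types is I.

For $i\le j$ all atoms of $\mu^i$ and $\nu^i$ have mass at most $1/(2r)$. Let $i<j$. The two fibres in (P3) then have total mass at most $1/r$ with respect to $\mu^i\wedge\nu^i$. The image of the remaining part of $\mu^i\wedge\nu^i$ is dominated by both $\mu^{i+1}$ and $\nu^{i+1}$. So $d(\mu^{i+1},\nu^{i+1})\le d(\mu^i,\nu^i)+1/r$, and
$$
d(\mu,\nu)\ge d(\mu^j,\nu^j)-h/r=d(\mu^j,\nu^j)-1/12.
$$
It remains to check that $d(\mu^j,\nu^j)\ge1/6$. There are four cases.

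(a) $\mu$ and $\nu$ have types I$(s)$ and I$(s')$, where $\{s,s'\}=\{2r,3r\}$. Push $\mu^j$ forward to $\Omega_{j'}$ along the chain of $\nu$. All point masses of the result are integer multiples of $1/s$, and each such multiple differs from $1/s'$ by at least $1/(6r)$. So the distance from the result to $\nu^{j'}$ is at least $s'/(12r)\ge1/6$.

(b) $\mu$ has type I and $\nu$ has type II. The support of $\mu^j$ has at most $3r$ points, and so its $\nu^j$-mass is at most $1/2$.

(c) $\mu$ has type II and $j<j'$. By (P2), applied to the chain of $\nu$, one of the two siblings carrying $\mu^j$ has $\nu^j$-mass at most $1/(2r)\le1/24$. Its $\mu^j$-mass is at least $1/3$.

(d) Both measures have type II and $j=j'$. If their pairs of siblings coincide, the masses of the left sibling differ by $1/6$. If not, then, since cylinders are nested or disjoint, one of the four siblings is disjoint from both members of the other pair. In this case the distance is at least $1/3$.
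\end{proof}

\begin{lemma}\label{L:hit}
Let $k\ge25r^2h=3600h^3$, and let $\mu_1,\dots,\mu_k$ be probability measures on $\Omega_0$ with successive supports. Then there are nonempty sets $S,S'\subset\{1,\dots,k\}$ such that $|S|\le|S'|\le\frac32|S|$ and
$$
\frac1{|S|}\sum_{i\in S}\mu_i\in\mathcal A,\qquad\frac1{|S'|}\sum_{i\in S'}\mu_i\in\mathcal B.
$$
\end{lemma}

\begin{proof}
We apply one and the same chain to all the measures, and call $\mu_i^j$ {\it alive} if it is not a Dirac measure. By (P1), $\max\operatorname{supp}\mu_i^j\le\min\operatorname{supp}\mu_{i+1}^j$. Hence a point lies in the supports of at most two alive measures, and at most seven measures are alive in $\Omega_h$.

If, for some chain and some $j$, there are $3r$ distinct Dirac measures among the $\mu_i^j$, then averages of $2r$ and of $3r$ of the corresponding $\mu_i$ have types I$(2r)$ and I$(3r)$. If, for some chain and some $j<h$, each of two siblings carries $8r$ alive measures, we average $6r$ from each sibling, and then $4r$ from the left one and $8r$ from the right one. At depth $j$ all atoms of these averages have mass at most $2/(12r)$, so the averages have types II$(1/2)$ and II$(1/3)$. In both situations we are done.

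Suppose that neither situation occurs. Then fewer than $3r$ of the $\mu_i$ are Dirac measures. We build a chain inductively. At depth $j$ call the number of alive measures carried by a cylinder its weight. Starting from $\Omega_j$, pass repeatedly to a half of the current cylinder of maximal weight, and let $\omega_j$ be the word reached. The fibre $\{\omega_j\}$ has weight zero. By (P2), every other fibre of $\pi_{\omega_j}$ weighs no more than its sibling, and hence less than $8r$. Also, fewer than $3r$ fibres have positive weight, since such fibres produce distinct Dirac measures at depth $j+1$. An alive measure becomes a Dirac measure exactly when it is carried by a fibre. So fewer than $24r^2$ measures are lost at each step, and
$$
k\le3r+24r^2h+7<25r^2h,
$$
a contradiction.
\end{proof}

\subsection{Construction of the norm.}

\begin{proof}[Proof of Theorem \ref{Th:tower}]
Let $h=\lfloor k^{1/3}/28\rfloor$, so that $k/6\ge3600h^3$. Identify $\Omega_0$ with $\{1,\dots,n\}$ and define
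$$
\|x\|:=\max\Big\{\frac{299}{300}\|x\|_2,\ \sup_{\mu\in\mathcal A}\sum_{i=1}^n|x(i)|\sqrt{\mu(i)}\Big\}.
$$
This norm is $1$-unconditional and satisfies the inequalities in the statement. For probability measures $\mu,\nu$, the Cauchy--Schwarz inequality applied to $\sqrt{\mu\wedge\nu}$ and $\sqrt{\mu\vee\nu}$ gives $\sum_i\sqrt{\mu(i)\nu(i)}\le\sqrt{1-d(\mu,\nu)^2}$. Since $\sqrt{1-1/144}<299/300$, Lemma \ref{L:sep} shows that
\begin{equation}\label{values}
\|x\|=1\ \text{ if }x^2\in\mathcal A,\qquad\|x\|=\frac{299}{300}\ \text{ if }x^2\in\mathcal B,
\end{equation}
where $x^2=(x(i)^2)_{i=1}^n$.

Let $\e=10^{-3}$, and suppose that successive blocks $u_1,\dots,u_k$ form a $(p,\e)$-system. Then
$$
(1+\e)^{-1}\le\|u_j\|_2\le\tfrac{300}{299}(1+\e)\le(1+\e)^5 .
$$
Hence $\sqrt k/2\le\|\sum_ju_j\|\le2\sqrt k$, and so $k^{|1/p-1/2|}\le4$. Moreover, at least $k/6$ of the numbers $\|u_j\|_2$ lie in an interval of the form $[\beta,(1+\e)\beta]$. Apply Lemma \ref{L:hit} to the corresponding measures $u_j^2/\|u_j\|_2^2$, and put
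$$
x=|S|^{-1/2}\sum_{j\in S}\frac{u_j}{\|u_j\|_2},\qquad x'=|S'|^{-1/2}\sum_{j\in S'}\frac{u_j}{\|u_j\|_2}.
$$
Then $x^2\in\mathcal A$ and $(x')^2\in\mathcal B$. By \eqref{values} and the definition of a $(p,\e)$-system,
$$
\frac{300}{299}=\frac{\|x\|}{\|x'\|}\le(1+\e)^3\Big(\frac32\Big)^{|1/p-1/2|}\le(1+\e)^3\Big(\frac32\Big)^{\log4/\log k}.
$$
As $(1+\e)^3<300/299$, this is impossible for large $k$.
\end{proof}

\begin{remark}
By \eqref{values} and Lemma \ref{L:hit}, the above norm is a $1$-Lipschitz function on $\ell^2_n$, $n\ge\tw(h)$, whose oscillation is at least $1/300$ on the Euclidean unit sphere of the span of any $3600h^3$ nonzero successive blocks. So the finite block stabilization principle for Lipschitz functions of Odell, Rosenthal and Schlumprecht \cite{ORS} also requires at least tower-type bounds, already in Euclidean space.
\end{remark}

\end{document}
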